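\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\W}{\mathbf{W}}

\begin{document}

\title[KPP systems in finite populations]{Non-cooperative Fisher--KPP systems:
speed of invasion in finite populations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fronts of non-cooperative Fisher--KPP systems are pulled by a leading edge
where densities fall far below one individual per site. We determine the speed
of the underlying individual-based model when the carrying capacity $K$ is
large. For any number of phenotypes and any competition matrix, we prove the
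expansion predicted by Brunet, Derrida, Mueller and Munier, including its
$\ln\ln K$ term, with an optimal error $O((\ln K)^{-3})$. For mutation rates of
order $K^{-\beta}$, we compute the limiting speed. The anomalous speeds of the
deterministic system are strictly reduced for every $\beta>0$ and disappear at
an explicit threshold smaller than $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

The starting point of this paper is the work of Girardin \cite{G1,G2} on KPP
systems, whose main example is the Lotka--Volterra
mutation--competition--diffusion system
\begin{equation}\label{eq:pde}
\partial_t\mathbf u-\mathbf D\partial_{xx}\mathbf u
=\operatorname{diag}(\mathbf r)\mathbf u+\mathbf M\mathbf u
-(\mathbf C\mathbf u)\circ\mathbf u .
\end{equation}
This system has no comparison principle and its wake can be complicated.
Nevertheless, its spreading speed \cite{G1} and the edge of its traveling waves
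\cite{G2} are given by the linearization at $\mathbf 0$. One consequence, found by
Elliott and Cornell \cite{EC1} and analyzed by Morris, B\"orger and Crooks
\cite{MBC}, is that the speed can remain strictly larger than that of every
isolated phenotype as the mutation rates go to $0$. Such speeds are called
\emph{anomalous}.

These predictions rely on arbitrarily small densities, whereas a population with
about $K$ individuals per site cannot have a density between $0$ and $1/K$. How
accurate is the linear speed for such a population? Do anomalous speeds occur in
it at all? These questions have been studied by simulations and formal arguments
in ecology and epidemiology \cite{EC2,GRG,KC}. We answer both rigorously.

The model and the two theorems are stated below. Section 2 contains the tools
common to both proofs, which occupy Sections 3 and 4. Section 5 comments on the
results and on their limits.

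\subsection{The individual-based KPP system}

Let $N\geq1$ and $[N]=\{1,\dots,N\}$. We write $\circ$ for the entry-by-entry
product, $\mathbf 1$ for the vector of ones and $\lambda_{PF}$ for the
Perron--Frobenius eigenvalue.

\subsubsection{Basic assumptions}
The coefficients are those of \eqref{eq:pde}.
\begin{itemize}
\item[$(H_1)$] The vectors $\mathbf d,\mathbf r$ and the matrix $\mathbf C$ have
positive entries.
\item[$(H_2)$] The matrix $\mathbf M$ is irreducible, has nonnegative off-diagonal
entries and satisfies $\mathbf 1^T\mathbf M=\mathbf 0$ (so $\mathbf M=0$ if $N=1$).
\end{itemize}
We set $\mathbf D=\operatorname{diag}(\mathbf d)$ and
$\mathbf L=\operatorname{diag}(\mathbf r)+\mathbf M$.

Let $K\geq1$. The number of individuals of type $i$ at site $x\in\mathbb Z$ and
time $t$ is $n_i(t,x)$, and $n=\sum_i n_i$. An individual of type $i$
\begin{itemize}
\item jumps to each neighboring site at rate $d_i$;
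\item gives birth to an individual of type $i$ on its site at rate $r_i$;
\item mutates to type $j\neq i$ at rate $m_{j,i}$;
\item is killed by each other individual of type $j$ on its site at rate $c_{i,j}/K$.
\end{itemize}
Its total death rate $\rho_i$ therefore satisfies, for two positive constants,
\begin{equation}\label{eq:rho}
\underline\rho\,(n-1)/K\leq\rho_i\leq\overline\rho\,(n-1)/K .
\end{equation}
Nothing else about the competition will be used. The initial population is any
finite nonempty configuration. The total population is dominated by a Yule
process, so it is finite and has moments of all orders. It never dies out.
The formal limit of $\mathbf n/K$ as $K\to+\infty$ is \eqref{eq:pde} with the
discrete Laplacian $\Delta f(x)=f(x+1)+f(x-1)-2f(x)$.

\subsubsection{Speeds}
\begin{defn}
Let $X(t)$ be the rightmost occupied site. The \emph{lower and upper speeds} are
\[
\underline c_K=\liminf_{t\to+\infty}\frac{X(t)}t,\qquad
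\overline c_K=\limsup_{t\to+\infty}\frac{X(t)}t .
\]
\end{defn}

The lattice version of the minimal wave speed of \cite{G1} is
\[
c^\star=\min_{z>0}\frac{\lambda(z)}z,\qquad
\lambda(z)=\lambda_{PF}\big(2(\cosh z-1)\mathbf D+\mathbf L\big).
\]
The function $s\mapsto\lambda_{PF}(s\mathbf D+\mathbf L)$ is convex \cite{Co} and
its slope is at least $\min d_i$. Moreover $\lambda(0)\geq\min r_i$. Hence
$\lambda''>0$, the minimum is attained at a unique $\mu>0$, and
$\lambda'(\mu)=c^\star$.

\subsection{Results: fixed mutation rates}

\begin{thm}\label{thm:fixed}
Assume $(H_1)$--$(H_2)$ and let
\[
c_K=c^\star-\frac{\pi^2\mu\lambda''(\mu)}{2\,(\ln K+3\ln\ln K)^2}.
\]
There exist $C$ and $K_0$ such that, for all $K\geq K_0$ and all initial
populations, almost surely,
\[
c_K-\frac C{(\ln K)^3}\leq\underline c_K\leq\overline c_K\leq c_K+\frac C{(\ln K)^3}.
\]
\end{thm}

Section 3 contains the proof. The competition matrix does not appear in $c_K$,
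and no formula with this property can have a smaller error term
(Subsection 5.1).

The correction of order $(\ln K)^{-2}$ was predicted by Brunet and Derrida
\cite{BD}, and the term $3\ln\ln K$ by Brunet, Derrida, Mueller and Munier
\cite{BDMM}. The closest rigorous results concern one type and rely on
monotonicity. Mueller, Mytnik and Quastel \cite{MMQ} proved the first correction
for the scalar KPP equation with noise, with an error
$O(\ln\ln K/(\ln K)^3)$, which is the size of the second one. B\'erard and
Gou\'er\'e \cite{BG} proved the first correction for branching random walks in
which only the $K$ rightmost particles are kept. For the Brownian version of that
model, Maillard \cite{Ma} described the front on the time scale $(\ln K)^3$ from
well-prepared initial data, and the term $3\ln\ln K$ appears there. His work
builds on that of Berestycki, Berestycki and Schweinsberg \cite{BBS} on branching
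Brownian motion with absorption. For a one-type model without monotonicity,
Maillard and Penington \cite{MP} obtained the speed at leading order.

To our knowledge, neither correction was known for systems, and the second one
was not known for a locally regulated population even when $N=1$.

\subsection{Results: vanishingly small mutations}

We now let the mutation rates depend on $K$, under the following assumption.
\begin{itemize}
\item[$(H_3)$] $N\geq2$ and $m_{i,j}>0$ for all $i\neq j$.
\end{itemize}
When $N=2$, this follows from $(H_2)$. Define
\[
v_i(z)=\frac{2d_i(\cosh z-1)+r_i}z,\qquad \hat c=\max_{i\in[N]}\min_{z>0}v_i(z).
\]
Thus $\hat c$ is the speed of the fastest isolated phenotype. For $c\geq\hat c$,
the set $\{z>0\mid v_i(z)\leq c\}$ is an interval $[z_i^-(c),z_i^+(c)]$. The ratio
\[
\varphi(c)=\frac{\min_i z_i^+(c)}{\max_i z_i^-(c)}
\]
is continuous, strictly increasing and unbounded. For $\beta\geq0$, let
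\[
c(\beta)=\min\{c\geq\hat c\mid\varphi(c)\geq1-2\beta\}.
\]
Then $c(0)=\min_z\max_i v_i(z)$ is the limit of $c^\star$ as the mutation rates
vanish. It is anomalous exactly when $\varphi(\hat c)<1$.

\begin{thm}\label{thm:rare}
Assume $(H_1)$--$(H_3)$, let $\beta\in(0,1)$ and replace $\mathbf M$ by
$K^{-\beta}\mathbf M$. For all $\varepsilon>0$ there exists $K_0$ such that, for
all $K\geq K_0$ and all initial populations, almost surely,
\[
c(\beta)-\varepsilon\leq\underline c_K\leq\overline c_K\leq c(\beta)+\varepsilon .
\]
\end{thm}

Section 4 contains the proof. In the anomalous case, set
\[
\beta^\star=\tfrac12\big(1-\varphi(\hat c)\big)\in\big(0,\tfrac12\big).
\]
Then $\hat c<c(\beta)<c(0)$ for $0<\beta<\beta^\star$, and $c(\beta)=\hat c$ for
$\beta\geq\beta^\star$. In ecological terms, a large supply of mutants is not
enough for an anomalous invasion. If $\beta^\star\leq\beta<1$, each saturated site
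produces about $K^{1-\beta}$ mutants per unit of time, and yet the anomaly is lost.

\section{Main tools: test functions and two speed criteria}

Throughout, $C$ denotes large positive constants which may change from line to
line and depend neither on $K$ nor on the initial population. We write $f\asymp g$ for
$C^{-1}g\leq f\leq Cg$. The constants of this section do not depend on $\mathbf M$.

A \emph{test function} is a bounded Lipschitz function $\W:\R\to[0,+\infty)^N$
of class $\mathcal C^1$ outside a finite set. Differential inequalities are only
required outside a finite set. For $c>0$, let
\[
\A_c\W=\mathbf D\Delta\W-c\W'+\mathbf L^T\W .
\]
Test functions are evaluated at $\xi=x-ct-b$, where $b\in\R$ is the origin of the
moving frame. The \emph{drift} of a process is the integrand in Dynkin's formula.

\subsection{Preparatory lemmas}

\begin{lem}\label{lem:moment}
For all $t>0$ and $x\in\mathbb Z$, $\E[n(t,x)^2]\leq CK^2(1+1/t)^2$.
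\end{lem}

\begin{proof}
Let $q_x=\E[n(\cdot,x)^2]$. By \eqref{eq:rho}, the inequalities $n\leq n^2$ and
$n(n-1)(2n-1)\geq n^3-n^2$, and Jensen's inequality,
\[
q_x'\leq C_0\sup_{x'}q_{x'}-\underline\rho\,q_x^{3/2}/K .
\]
For $C$ large, $\overline q=CK^2(1+1/t)^2$ satisfies the reverse inequality.
It exceeds $\sup_x q_x$ for small $t$, and
$((q_x-\overline q)_+)'\leq C_0\sup_{x'}(q_{x'}-\overline q)_+$. Gronwall's lemma
gives $q_x\leq\overline q$.
\end{proof}

\begin{defn}
A \emph{subsolution with speed $c$} is a test function with values in $[0,1)^N$
such that
\begin{equation}\label{eq:sub}
(\A_c\W)_i\geq r_iW_i^2\quad\text{for all }i\in[N].
\end{equation}
\end{defn}

With a subsolution we associate McKean's product \cite{McK},
\[
\Pi(t)=\prod_{x,i}\big(1-W_i(\xi)\big)^{n_i(t,x)}\in(0,1].
\]
Without competition it would be a supermartingale. The next lemma bounds the
effect of competition. The point of (ii) is that a crowded site makes $\Pi$
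small, so that no pointwise bound on the density is needed.

\begin{lem}\label{lem:product}
Let $\W$ be a subsolution with speed $c$, with $c$ in a fixed compact subset of
$(0,+\infty)$, and let $K\geq3$.
\begin{enumerate}
\item[(i)] The drift of $\Pi$ is at most $CK^{-1}\sum_x n(t,x)^2\max_iW_i(\xi)$.
\item[(ii)] Assume that $\W=\mathbf 0$ on $(-\infty,0]$ and that, for some
$\Theta>0$, $\min_iW_i\geq\Theta K^{-1}\min(\xi,1)$ on $(0,+\infty)$. Let
$\tau\leq T$ be a stopping time before which all individuals have
$\xi\leq(\ln K)^2$. Then
\[
\E[\Pi(\tau)]\leq\Pi(0)+C(1+T)(\ln K)^2\,\Theta^{-1/2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
An individual of type $i$ contributes to the drift the quantity
$-(\A_c\W)_i+r_iW_i^2+\rho_iW_i\leq\rho_iW_i$, multiplied by the product over all
other individuals. Let $S_x=\sum_in_i(t,x)W_i(\xi)$. For an individual at $x$,
that product is at most $\e^{1-S_x}$. Hence the drift is at most
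\[
\frac CK\sum_x n(t,x)\,S_x\e^{-S_x},
\]
which gives (i). For (ii), we use $S\e^{-S}\leq S^{-1/2}$,
$S_x\geq n\min_iW_i$ and Lemma \ref{lem:moment}:
\[
\E[\Pi(\tau)]-\Pi(0)\leq C\Theta^{-1/2}\int_0^T(1+t^{-1/2})
\sum_{0<\xi\leq(\ln K)^2}\min(\xi,1)^{-1/2}\,\mathrm dt .
\]
The sites with $\xi\geq1$ contribute at most $C(1+T)(\ln K)^2$ to the integral.
At most $2+cT$ sites ever have $\xi\in(0,1)$. For each of them
$\xi=c(t_x-t)$ with $t_x>0$, and
$\int_{(t_x-1/c)_+}^{t_x}(1+t^{-1/2})(t_x-t)^{-1/2}\,\mathrm dt\leq C$.
\end{proof}

Subsolutions will be glued together by the following observation. Suppose that $W_i=g_i$ near
$\xi$, that $\W\geq\mathbf g$ on $[\xi-1,\xi+1]$ and that $\mathbf g$ satisfies
the $i$-th inequality of \eqref{eq:sub} at $\xi$. Then so does $\W$.

Two scalar functions serve as building blocks:
\[
\chi(\xi)=(\e^{\kappa_1\xi}-1)_+,\qquad F(\xi)=\frac1{1+\e^{-\kappa_0\xi}}.
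\]
Given a bound on $c$, we take $\kappa_1$ so large that
$d_i(\e^{\kappa_1}-2)\geq c\kappa_1$ for all $i$. Then
$d_i\Delta\chi-c\chi'\geq0$. Since $\mathbf L^T\mathbf 1=\mathbf r$, for any $a>0$
the function $a\chi\mathbf 1$ satisfies \eqref{eq:sub} wherever $a\chi\leq1$.
Next, $|\Delta F|+|F'|\leq C\kappa_0F(1-F)$ for $\kappa_0\leq1$. We take
$\kappa_0>0$ so small that $F\mathbf 1$ is a subsolution.

\subsection{A criterion for the upper speed}

\begin{lem}\label{lem:upper}
Let $c,\kappa,\Gamma,a,\varepsilon>0$. Let $\W$ be a test function such that
$\lim_{-\infty}W_i=0$ and $\liminf_{+\infty}W_i>1$ for all $i$. Assume that,
whenever $W_i(\xi)\leq1$,
\begin{gather}
(\A_c\W)_i(\xi)\leq\min\big(\Gamma W_i(\xi),\ \varepsilon K^{-1}\e^{-\kappa|\xi|}\big),
\label{eq:U1}\\
W_j(\xi'-a)\leq\tfrac18\e^{-\Gamma}W_i(\xi)\quad\text{for all }j\in[N],\ |\xi'-\xi|\leq1.
\label{eq:U2}
\end{gather}
Then $\overline c_K\leq c+Ca\varepsilon$ almost surely, where $C$ may depend on $\kappa$.
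\end{lem}

\begin{proof}
The drift of $Z=\sum_{x,i}n_iW_i(\xi)$ is at most $\sum_{x,i}n_i(\A_c\W)_i$.
Choose $b$ such that $Z(0)\leq\e^{-\Gamma}/4$ and let $\tau$ be the first time
when $Z\geq1$. Before $\tau$, every individual has $W_i(\xi)<1$. We use the first
bound in \eqref{eq:U1} up to time $1$, and afterwards the second one together with
Lemma \ref{lem:moment}. This gives
\[
\Prob(\tau\leq t)\leq\E[Z(\tau\wedge t)]\leq\tfrac14+C_1\varepsilon t .
\]
Hence $\tau>1/(4C_1\varepsilon)$ with probability at least $1/2$.

Each individual present just before $\tau$ gives rise at time $\tau$ to at most
two individuals, within distance $1$. By \eqref{eq:U2}, replacing $b$ by $b+a$
brings $Z(\tau)$ back below $\e^{-\Gamma}/4$, and we start again. By the strong
Markov property and the law of large numbers, the number of restarts before time
$t$ is almost surely at most $(8C_1\varepsilon+o(1))t$. Finally $X(t)-ct-b$ is
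bounded above, where $b$ is the current origin.
\end{proof}

\subsection{A criterion for the lower speed}\label{sub:lower}

Let $V\not\equiv0$ be a continuous nonnegative function on $\R$ which vanishes
near $-\infty$ and satisfies, for some $\kappa>0$,
\begin{equation}\label{eq:shift}
V(\xi-a)\leq\e^{-\kappa a}V(\xi)\quad\text{for all }a\geq0 .
\end{equation}
We locate the front at the unique $P(t)$ such that $\sum_xn(t,x)V(x-P(t))=1$.
Since $0<V(X-P)\leq1$, the difference $X-P$ is bounded.

A jump of an individual moves $P$ by at most $1$. A birth or a death multiplies
$n(t,x)$ by a factor in $[1/2,2]$, because an isolated individual cannot die.
Hence the jumps of $P$ are bounded by $J=\max(1,\kappa^{-1}\ln2)$.

Given $c>0$, $A\geq1$ and $T>0$, we take $b=P(0)$ as origin and set
\[
B(t)=P(t)-ct-b,\qquad\tau=T\wedge\inf\{t\geq0\mid B(t)\notin(-A,1)\}.
\]
Let $\mathsf{Ret}$ be the event of retreat, $\{B(\tau)\leq-A\}$. By construction,
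\begin{equation}\label{eq:three}
\begin{gathered}
\sum_xnV(\xi)=1\ \text{ at time }0,\qquad
\sum_xnV(\xi-1)\leq1\ \text{ before }\tau,\\
\sum_xnV(\xi+A)\leq1\ \text{ at time $\tau$ on }\mathsf{Ret}.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:lower}
If $\Prob(\mathsf{Ret})\leq1/(2(A+J+1))$ for every initial population, then
$\underline c_K\geq c-(A+1)/T$ almost surely.
\end{lem}

\begin{proof}
The variable $B(\tau)+(A+1)\tau/T$ is bounded. It is at least $-A-J$ on
$\mathsf{Ret}$ and at least $1$ elsewhere, so its mean is at least $1/2$.
Restarting at $\tau$ repeatedly defines times $\tau_j$, which tend to infinity
because $B$ has left limits. By the law of large numbers for bounded martingale
differences, $B(\tau_j)+(A+1)\tau_j/T\to+\infty$. Since $B\geq B(\tau_j)-A$ on
$[\tau_j,\tau_{j+1})$, the result follows.
\end{proof}

\section{The speed of the fronts: fixed mutation rates}

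In this section we prove Theorem \ref{thm:fixed}. We take $K$ large and set
\[
\ell=\frac{\ln K+3\ln\ln K}\mu,\qquad\text{so that}\qquad\e^{\mu\ell}\asymp K\ell^3 .
\]

\subsection{Preparatory lemmas}

The following functions are vector-valued versions of the sine weights of \cite{BBS}.

\begin{lem}\label{lem:sine}
There exists $s>0$ such that, for all large real $k$, there are a speed
\[
\sigma_k=c^\star-\frac{\pi^2\lambda''(\mu)}{2\mu k^2}+O(k^{-4}),
\]
numbers $s_i\in[-s,s]$ and an analytic solution $\mathbf w^k$ of
$\A_{\sigma_k}\mathbf w^k=\mathbf 0$ such that, on $[-k/4,5k/4]$,
\[
w_i^k(\xi)=\vartheta_i(\xi)\,\e^{\mu(\xi-k)}\min(\xi+s_i,\ k-\xi-s_i)
\quad\text{with }\vartheta_i\asymp1 .
\]
\end{lem}

\begin{proof}
The simple eigenvalue $\lambda(z)$ and an associated left eigenvector
$\boldsymbol\phi(z)$, positive for real $z$, extend analytically near $\mu$, and
\begin{equation}\label{eq:exp}
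\A_c\big(\e^{z\xi}\boldsymbol\phi(z)\big)=(\lambda(z)-cz)\,\e^{z\xi}\boldsymbol\phi(z).
\end{equation}
We can write $\lambda(z)/z=c^\star+\frac{\lambda''(\mu)}{2\mu}\omega(z)^2$, where
$\omega$ is analytic, real on the real axis, and satisfies $\omega(\mu)=0$ and
$\omega'(\mu)=1$. For small real $u$, the point $\omega^{-1}(\mathrm iu)$ has
real part $\mu+O(u^2)$ and imaginary part $u+O(u^3)$. Hence there is
$z=\mu_k+\mathrm i\pi/k$, with $\mu_k=\mu+O(k^{-2})$, such that
$\sigma_k=\lambda(z)/z$ is real and has the stated expansion. Set
\[
w_i^k(\xi)=k\e^{-\mu_kk}\operatorname{Im}\big(\e^{z\xi}\phi_i(z)\big)
=k|\phi_i(z)|\,\e^{\mu_k(\xi-k)}\sin\frac{\pi(\xi+s_i)}k .
\]
The numbers $s_i=\frac k\pi\arg\phi_i(z)$ are bounded, and the estimate follows.
\end{proof}

Notice that $\sigma_{\ell-A}=c_K+O(\ell^{-3})$ for every fixed $A\geq0$. Define next
\[
V_k(\xi)=\e^{\mu(\xi-k)}\min\Big(\xi_+,\ \frac2\mu+(k-\xi)_+\Big).
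\]
This function satisfies \eqref{eq:shift} with $\kappa=\mu/2$, and
\begin{equation}\label{eq:narrow}
V_{k-A}\geq\frac{\e^{\mu A}}{1+\mu A/2}V_k\geq\e^{\mu A/2}V_k\quad\text{for }A\geq0 .
\end{equation}

\begin{lem}\label{lem:Wk}
For all large $k$ there is a subsolution $\W^k$ with speed $\sigma_k$ such that,
uniformly in $k$, $i$ and $\xi$,
\[
-\ln\big(1-W_i^k(\xi)\big)\asymp\ln\big(1+V_k(\xi)\big).
\]
\end{lem}

\begin{proof}
The constants $a_1,\dots,a_4>0$ below do not depend on $k$. Let $\nu=3\mu/2$ and
\[
\mathbf g=\mathbf w^k+a_1\e^{\nu(\xi-k)}\boldsymbol\phi(\nu).
\]
We take $a_1$ so small that $\mathbf g\leq\mathbf 0$ on $[k+s+1,k+s+2]$. Since
$\nu>\mu$, also $\mathbf g\leq\mathbf 0$ on $[-s-2,-s-1]$ for large $k$. By
\eqref{eq:exp} and $\lambda(\nu)>c^\star\nu>\sigma_k\nu$, on $[-s-2,k+s+2]$ we have
\[
g_i^2\leq C\e^{\nu(\xi-k)}\leq C'(\A_{\sigma_k}\mathbf g)_i .
\]
For small $a_2$, the function $a_2\mathbf g$ therefore satisfies \eqref{eq:sub}
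there and is at most $1/2$. Consider the three functions
\[
\begin{array}{ll}
a_3\e^{-\mu k}\chi(\xi+s+2)\,\mathbf 1&\text{on }(-\infty,s+2],\\
a_2\mathbf g(\xi)&\text{on }[-s-2,k+s+2],\\
F(\xi-k-a_4)\,\mathbf 1&\text{on }[k-s-2,+\infty).
\end{array}
\]
For $a_3$ small and $a_4$ large, the second one exceeds the first on $[s+1,s+2]$
and the third on $[k-s-2,k-s-1]$. Thus each function is dominated by another one
within distance $1$ of the endpoints of its interval. Their componentwise maximum
is then a subsolution, by gluing. We translate it to the right by $s+2$.
The estimate follows from the explicit forms of $\chi$ and $F$ and from Lemma
\ref{lem:sine}.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{prop:up}
Almost surely, $\overline c_K\leq\sigma_\ell+C\ell^{-3}$.
\end{prop}

\begin{proof}
Let $a_0$ be a constant such that $a_0w_i^\ell\geq2$ on $[\ell-s-2,\ell-s-1]$
for all $i$, and set
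\[
W_i(\xi)=a_0\,w_i^\ell\big(\min(\xi,\ell-s-1)\big)\,1_{\xi\geq-s_i}
+\e^{-\mu\ell}\e^{-\mu|\xi|}.
\]
If $W_i(\xi)\leq1$, then $\xi<\ell-s-2$. In this range, $\A_{\sigma_\ell}$ applied
to the first term vanishes for $|\xi|>s+1$ and is $O(\e^{-\mu\ell})$ for
$|\xi|\leq s+1$. Hence
$(\A_{\sigma_\ell}\W)_i\leq C\e^{-\mu\ell}\e^{-\mu|\xi|}$. This is \eqref{eq:U1}
with $\kappa=\mu$, $\Gamma=C$ and $\varepsilon=C\ell^{-3}$. Moreover
\[
W_i(\xi)\asymp\e^{\mu(\xi-\ell)}\min(1+\xi_+,\ell-\xi)\quad\text{for }\xi\leq\ell-s-1 .
\]
Thus $W_j(\xi'-a)\leq C(1+a)\e^{-\mu a}W_i(\xi)$ for $a\geq1$, and \eqref{eq:U2}
holds with a constant $a$. Lemma \ref{lem:upper} concludes.
\end{proof}

\subsection{The edge of the front}

We now use the setting of Subsection \ref{sub:lower}, with two constants
$A\geq1$ and $\varepsilon\in(0,1)$ to be chosen later, and with
\begin{gather*}
h=\frac{13\ln\ell}\mu,\qquad V(\xi)=V_{\ell-h}(\xi-h),\qquad k=\ell-A,\\
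c=\sigma_k,\qquad T=\varepsilon\ell^3,\qquad t_1=\ell^{5/2}.
\end{gather*}
The constants $C$ do not depend on $A$ or $\varepsilon$. How large $K$ must be may
depend on them, and so may the terms $o(1)$, which are uniform in the initial
population. By translation, we assume $b\in[0,1)$.

Before $\tau$, \eqref{eq:three} gives
\begin{equation}\label{eq:crude}
n(t,x)\leq C\e^{\mu(\ell-\xi)}\leq CK\ell^3\e^{-\mu\xi}\quad\text{for }\xi\geq h+2 .
\end{equation}
In particular all individuals have $\xi\leq\ell+C$. To obtain the term
$3\ln\ln K$ we must remove the factor $\ell^3$. We show that after time $t_1\ll T$
the population lies below the profile $\xi\e^{-\mu\xi}$, which is the edge of the
deterministic critical wave \cite[Theorem 1.1]{G2}. As in \cite{HNRR}, this
profile comes from the linearized problem with a boundary at the front.

\begin{prop}\label{prop:edge}
There exist constants $\delta\in(0,1/10]$ and $C_2$ such that, with $R=\delta\ell$,
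the following holds with probability $1-o(1)$. For all $t\in[t_1,\tau)$,
\begin{equation}\label{eq:edge}
n(t,x)\leq C_2K(1+\xi)\e^{-\mu\xi}\quad\text{whenever }0\leq\xi\leq R .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the noise is small.} Let $H=\lceil\ell^4\rceil$ and let $Q_{i,x}$
be the martingale part of $n_i(\cdot,x)$, started from $0$ at time $1$. Its
bracket grows at rate at most $C\sum_{|x'-x|\leq1}n(t,x')+Cn(t,x)^2/K$, whose
mean is at most $CK$ by Lemma \ref{lem:moment}. By Doob's inequality,
$\E[\sup_{[1,T]}Q_{i,x}^2]\leq CK\ell^3$. Counting upward jumps, we also get
$\E[\sup_{[1,T]}n(\cdot,x)]\leq CK\ell^3$. Hence, with probability $1-o(1)$,
\[
|Q_{i,x}(t)|\leq K^{2/3}\quad\text{and}\quad n(t,\pm H)\leq K^2
\qquad\text{for all }i,\ |x|\leq H,\ t\in[1,T].
\]
We fix a realization in this event for the rest of the proof.

\emph{Step 2: the density is bounded.} The function $u=(n-\sum_iQ_{i,x})/K$ is
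continuous and piecewise affine in $t$. It satisfies $|u-n/K|\leq1$ and
\[
\partial_tu\leq C\max_{|x'-x|\leq1}n(t,x')/K-\underline\rho\,(n/K)^2 .
\]
Let $\overline u=C_1(1+\frac1{t-1})+2^{|x|-H}K$ with $C_1$ large. Then
$u<\overline u$ near $t=1$ and at $|x|=H$. At a first contact point, the left
derivative of $u$ would be at most
$C\overline u-\underline\rho\,\overline u^2/4<-\overline u^2/C_1\leq\partial_t\overline u$,
which is impossible. Therefore
\begin{equation}\label{eq:bounded}
n(t,x)\leq CK\quad\text{for }t\in[2,T],\ |x|\leq H/2 .
\end{equation}
This region contains all the points considered below.

\emph{Step 3: a backward random walk.} Let $\mathbf p$ be a positive right
eigenvector associated with $\lambda(\mu)=\mu c^\star$. Set
\[
y_i=\frac{\e^{\mu\xi}n_i}{Kp_i},\qquad
\tilde y_i=\frac{\e^{\mu\xi}(n_i-Q_{i,x})}{Kp_i},\qquad
\gamma=\mu(c^\star-c)\asymp\ell^{-2}.
\]
Let $(\Xi_\theta,I_\theta)_{\theta\geq0}$ be the Markov chain on
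$\mathbb Z\times[N]$ which goes from $(x,i)$ to $(x\mp1,i)$ at rate
$d_i\e^{\pm\mu}$ and to $(x,j)$ at rate $m_{i,j}p_j/p_i$. Denote its generator by
$\mathcal G$, its law by $\mathsf P$ and its expectation by $\mathsf E$, and let
$\xi_\theta=\Xi_\theta-c(t-\theta)-b$.

For $-2\leq\xi\leq2R$ we have
$|\tilde y_i-y_i|\leq CK^{-1/3}\e^{2\mu R}\leq K^{-1/10}$. Dropping the
competition term, for $-1\leq\xi\leq2R-1$,
\[
\partial_t\tilde y\leq-\mu c\,\tilde y+(\mathcal G+\mu c^\star)y
\leq(\mathcal G+\gamma)\tilde y+CK^{-1/10}.
\]
Start the chain from $(x,i)$ and let $\zeta\leq t-2$ be a stopping time up to which
$\xi_\theta\in[-1,2R-1]$. Since $K^{-1/10}/\gamma\to0$, Dynkin's formula gives
\begin{equation}\label{eq:FK}
y_i(t,x)\leq\mathsf E\Big[\e^{\gamma\zeta}\big(1+y_{I_\zeta}(t-\zeta,\Xi_\zeta)\big)\Big].
\end{equation}

We need two facts about the chain. First, the invariant law of $I$ is proportional
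to $(\phi_i(\mu)p_i)_i$. Under this law the mean of $2d_i\sinh\mu$ is
$\lambda'(\mu)=c^\star$. Solving the Poisson equation for $I$, we find constants
$q_i\geq1$ such that, with $Y_\theta=\xi_\theta+q_{I_\theta}$,
\[
Y_\theta+(c^\star-c)\theta\quad\text{is a martingale.}
\]
Its bracket grows at a rate $\asymp1$. Second, conditionally on $I$, the numbers
of left and right jumps are independent Poisson variables with means
$\asymp\theta$. Hence $\sup_{x'}\mathsf P(\Xi_\theta=x')\leq C\theta^{-1/2}$.

\emph{Step 4: a bound at $\xi=R$.} By \eqref{eq:three}, before $\tau$,
\begin{equation}\label{eq:L1}
\sum_{R/2\leq\xi\leq3R/2}\ \sum_iy_i(t,x)\leq C\ell^2 .
\end{equation}
Let $\varrho=\min(R/2-|\xi-R|,\sqrt{t-2})$ and let $S<+\infty$ be the supremum of
$\varrho\,y_i(t,x)$ over $i\in[N]$, $t\in[2,\tau)$ and $|\xi-R|\leq R/2$. Fix a large
constant $\varrho_0$ and a small constant $\alpha\in(0,1)$.

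If $\varrho\leq\varrho_0$, then $\varrho y_i\leq C\ell^2$. Otherwise, let
$\zeta$ be the minimum of $\alpha\varrho^2/4$ and of the first time when
$|\xi_\theta-\xi_0|\geq\varrho/2-1$. At the point reached at time $\zeta$, the
function $\varrho$ has at least half of its initial value. By Doob's inequality,
$\mathsf P(\zeta<\alpha\varrho^2/4)\leq C\alpha$. Moreover $\e^{\gamma\zeta}\leq C$.
By \eqref{eq:FK}, \eqref{eq:L1} and the second fact above,
\[
y_i(t,x)\leq C+\frac{C\ell^2}{\sqrt\alpha\,\varrho}+C\alpha\frac S\varrho,
\]
with $C$ independent of $\alpha$. For $\alpha$ small, this gives
$S\leq C\ell^2+S/2$. Consequently, with $t_0=2+R^2$,
\begin{equation}\label{eq:right}
y_i(t,x)\leq C\ell\quad\text{for }t\in[t_0,\tau),\ \xi\in[R,R+1].
\end{equation}

\emph{Step 5: conclusion.} Start the chain from $\xi_0=\xi\in[0,R]$ and let
$\zeta$ now be the exit time of $\xi_\theta$ from $[0,R]$. Up to $\zeta$, $Y$ is a
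supermartingale with values in $[0,2R]$, and $Y(4R-Y)$ has drift at most $-1/C$.
Therefore
\[
\mathsf P(\xi_\zeta\geq R)\leq C(1+\xi)/R,\qquad
\mathsf E[\zeta]\leq C(1+\xi)R,
\]
with $C$ independent of $\delta$. We fix $\delta$ so small that
$\mathsf E[\zeta]\leq1/(4\gamma)$ for all starting points. By the Markov property,
$\mathsf E[\zeta^j]\leq j!\,(4\gamma)^{-j}$ for all $j$. Hence
$\mathsf E[\e^{2\gamma\zeta}]\leq2$ and
\[
\mathsf E[\e^{\gamma\zeta}]-1
=\gamma\,\mathsf E\int_0^\zeta\e^{\gamma(\zeta-\theta)}\,\mathrm d\theta
\leq2\gamma\,\mathsf E[\zeta].
\]
It follows that $\mathsf E[\e^{\gamma\zeta};\xi_\zeta\geq R]\leq C(1+\xi)/\ell$.

Apply \eqref{eq:FK} with $\zeta\wedge(t-t_0)$. At a left exit, $y\leq C$ by
\eqref{eq:bounded}. At a right exit, \eqref{eq:right} holds. At time $t_0$, we have
$y\leq C\ell^{13}$ on $[0,R]$ by \eqref{eq:crude} and \eqref{eq:bounded}. Thus
\[
y_i(t,x)\leq C+C(1+\xi)+C\ell^{13}\e^{-\gamma(t-t_0)}.
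\]
The last term is bounded for $t\geq t_1$, and \eqref{eq:edge} follows.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{prop:low}
For suitable constants $A$ and $\varepsilon$, almost surely,
$\underline c_K\geq\sigma_{\ell-A}-(A+1)/(\varepsilon\ell^3)$.
\end{prop}

\begin{proof}
We estimate $\Prob(\mathsf{Ret})$ separately before and after $t_1$. Note that
$V(\xi+A)=V_{\ell-h}(\xi+A-h)$ can be written
\begin{equation}\label{eq:VA}
V(\xi+A)=\e^{\mu(\xi-k)}\min\Big((\xi+A-h)_+,\ \frac2\mu+(k-\xi)_+\Big).
\end{equation}

\emph{Before $t_1$.} Let $\Pi_1$ be the product associated with $\W^{k-h}$,
evaluated at $\xi'=x-\sigma_{k-h}t-b-h$. Since
$|\sigma_k-\sigma_{k-h}|\leq Ch\ell^{-3}$, we have $|\xi'-(\xi-h)|\leq1$ for
$t\leq t_1$.

At time $0$, every individual has $V(\xi)\leq1$. By \eqref{eq:narrow} and concavity,
\[
\ln\big(1+V_{k-h}(\xi-h)\big)\geq\ln\big(1+\e^{\mu A/2}V(\xi)\big)\geq\tfrac12\mu AV(\xi).
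\]
Hence $\Pi_1(0)\leq\e^{-A/C}$ by Lemma \ref{lem:Wk} and \eqref{eq:three}. Since
$K\e^{-\mu(k-h)}\geq\ell^{10}/C$, Lemma \ref{lem:product}(ii) applies with
$\Theta=\ell^{10}/C$ and gives
\begin{equation}\label{eq:Pi1}
\E[\Pi_1(\tau\wedge t_1)]\leq\e^{-A/C}+C\ell^{-1/2}.
\end{equation}
By \eqref{eq:VA}, $V_{k-h}(\xi')\leq V_{k-h}(\xi-h+1)\leq\e^\mu V(\xi+A)$. So
$\Pi_1(\tau)\geq1/C$ on $\mathsf{Ret}\cap\{\tau\leq t_1\}$, and this event has
probability at most $C\e^{-A/C}+o(1)$.

\emph{After $t_1$.} Let $\Pi_2$ be the product associated with $\W^k(\xi)$. Since
$V_{k-h}(\xi-h+1)\leq\e^\mu V_k(\xi)$, Lemma \ref{lem:Wk} yields a constant
$\alpha\in(0,1]$ such that $\Pi_2(t_1)\leq\Pi_1(t_1)^\alpha$. By \eqref{eq:Pi1}
and Jensen's inequality,
\[
\E[\Pi_2(t_1);\tau>t_1]\leq\e^{-A/C}+o(1).
\]
Let $\tau'$ be the first time after $t_1$ at which \eqref{eq:edge} fails. Then
$\Prob(\tau'<\tau)=o(1)$. On $[t_1,\tau\wedge\tau')$, Lemma
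\ref{lem:product}(i), \eqref{eq:edge} and \eqref{eq:crude} bound the drift of
$\Pi_2$ by
\[
CK\e^{-\mu k}\Big(\sum_{0\leq\xi\leq R}(1+\xi)^3\e^{-\mu\xi}
+\ell^6\sum_{\xi>R}\xi\e^{-\mu\xi}\Big)\leq C\e^{\mu A}\ell^{-3}.
\]
Therefore
\[
\E[\Pi_2(\tau\wedge\tau');\tau>t_1]\leq\e^{-A/C}+C\e^{\mu A}\varepsilon+o(1).
\]

Consider the event $\mathsf{Ret}\cap\{t_1<\tau\leq\tau'\}$. For $\xi\geq2h$,
\eqref{eq:VA} gives $V_k(\xi)\leq2V(\xi+A)$. For $0\leq\xi\leq2h$, the bound
\eqref{eq:edge} holds at time $\tau$ up to one individual. Hence
\[
\sum_xn(\tau,x)V_k(\xi)\leq2+C\e^{\mu A}h^3\ell^{-3}+V_k(2h)\leq3,
\]
and $\Pi_2(\tau)\geq1/C$ on this event. Altogether,
\[
\Prob(\mathsf{Ret})\leq C\e^{-A/C}+C\e^{\mu A}\varepsilon+o(1).
\]
We choose $A$ large, then $\varepsilon$ small, then $K$ large, and apply Lemma
\ref{lem:lower}.
\end{proof}

Theorem \ref{thm:fixed} follows from Propositions \ref{prop:up} and \ref{prop:low}.

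\section{The speed of the fronts: vanishingly small mutations}

In this section we prove Theorem \ref{thm:rare}. Now
\[
(\A_c\W)_i=\mathcal B_iW_i+K^{-\beta}\sum_{j\neq i}m_{j,i}(W_j-W_i),\qquad
\mathcal B_if=d_i\Delta f-cf'+r_if,
\]
and $\mathcal B_i\e^{z\xi}=z(v_i(z)-c)\e^{z\xi}$. Constants may depend on $c$ and
$\beta$, and $K$ is large.

\subsection{The upper bound}

\begin{prop}\label{prop:up2}
If $c>c(\beta)$, there exists $\epsilon>0$ such that
$\overline c_K\leq c+CK^{-\epsilon}\ln K$ almost surely.
\end{prop}

\begin{proof}
Take $c'\in(c(\beta),c)$ and $z_i=\max(z_i^-(c'),\min_jz_j^+(c'))$. Then
$v_i(z_i)<c$ and $\min z_i/\max z_i>1-2\beta$. Fix $\theta$ and a small
$\kappa\in(0,\min z_i]$ such that
\[
(1-2\beta)_+<\theta<\frac{\min z_i}{\max z_i},\qquad
\theta z_i+(1-\theta)\kappa\leq z_j\ \text{ for all }i,j .
\]
Set $\epsilon=\beta-(1-\theta)/2>0$ and
\[
E_i=K^{-1/2}\e^{z_i\xi},\qquad G=K^{-1}\e^{-\kappa|\xi|},\qquad
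W_i=\min(E_i,2)+K^{-\epsilon}G .
\]
For $\xi\geq0$, we have $\min(E_j,2)\leq2E_j^\theta\leq2K^{(1-\theta)/2}E_i$. For
$\xi\leq0$, we have $E_j\leq K^{(1-\theta)/2}E_i^\theta G^{1-\theta}$. In both cases,
\[
K^{-\beta}\min(E_j,2)\leq2K^{-\epsilon}(E_i+G).
\]
Where $W_i\leq1$, it follows that
\[
(\A_c\W)_i\leq z_i(v_i(z_i)-c)E_i+CK^{-\epsilon}(E_i+G)\leq CK^{-\epsilon}G .
\]
This is \eqref{eq:U1} with $\Gamma=C$ and $\varepsilon=CK^{-\epsilon}$. At the same
points $\xi\leq C\ln K$, so $W_i(\xi)\geq K^{-C}\e^{\kappa\xi}$. Since
$W_j\leq3\e^{\kappa\xi}$ everywhere, \eqref{eq:U2} holds with $a=C\ln K$. Lemma
\ref{lem:upper} concludes.
\end{proof}

\subsection{The lower bound}

\begin{lem}\label{lem:relay}
There are speeds $c$ arbitrarily close to $c(\beta)$ with the following property.
After relabeling the types, for some $\epsilon>0$ and all large $K$, there is a
subsolution $\mathbf w$ with speed $c$ which vanishes on $(-\infty,0]$ and satisfies
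$w_1\geq K^{-1+\beta+3\epsilon}/C$ on $[1,3]$.
\end{lem}

\begin{proof}
\emph{Case $c(\beta)=\hat c$.} Say $\hat c=\min v_1$. Apply Lemma \ref{lem:Wk}
with $N=1$, jump rate $d_1$ and birth rate $r_1-\eta$. For $\eta$ small and $k$
large, both fixed, we obtain a speed $c$ close to $\hat c$ and a function $W$,
positive exactly on $(0,+\infty)$, with $\mathcal B_1W\geq\eta W$. Take
$w_1=\eta W/(2r_1)$, $w_i=0$ for $i\neq1$, and $\epsilon=(1-\beta)/3$.

\emph{Case $c(\beta)>\hat c$.} Let $c\in(\hat c,c(\beta))$. Then
$\varphi(c)<1-2\beta$, say $z_1^+<(1-2\beta)z_2^-$. Choose $\nu_1>z_1^+$,
$\nu_2\in(0,z_2^-)$ and $\epsilon>0$ such that
\begin{equation}\label{eq:nu}
\nu_1/\nu_2+4\epsilon<1-2\beta .
\end{equation}
Choose also $\nu_i'\in(z_i^-,z_i^+)$ for $i=1,2$. With $k=\ln K/\nu_2$, set
\[
g_1=K^{-1+\beta+3\epsilon}\big(\e^{\nu_1\xi}-\e^{\nu_1'\xi}\big)_+,\qquad
g_2=K^{-\epsilon}\big(\e^{\nu_2(\xi-k)}-\e^{\nu_2'(\xi-k)}\big)_+ .
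\]
These functions are positive on $(0,+\infty)$ and on $(-\infty,k)$ respectively.
Since $v_i(\nu_i')<c<v_i(\nu_i)$, we have $\mathcal B_ig_i\geq\eta g_i$ for a
constant $\eta>0$. Let $\psi(\xi)=\min((\xi-2)_+,1)$ and
\[
w_1=g_1\,\psi(k-\xi),\qquad w_2=g_2\,\psi(\xi),\qquad w_i=0\ \text{ for }i\geq3 .
\]
By \eqref{eq:nu}, $\mathbf w\to\mathbf 0$ uniformly as $K\to+\infty$. Hence
\eqref{eq:sub} holds wherever $\mathcal B_iw_i\geq\eta w_i$. This leaves two
intervals, where we use the mutation terms.

For $i=2$ on $[2,4]$, the terms involving $w_2$ are $O(K^{-1-\epsilon})$, whereas
$K^{-\beta}m_{1,2}w_1\geq K^{-1+3\epsilon}/C$. For $i=1$ on $[k-4,k-2]$, the terms
involving $w_1$ are $O(K^{-1+\beta+3\epsilon+\nu_1/\nu_2})$, whereas
$K^{-\beta}m_{2,1}w_2\geq K^{-\beta-\epsilon}/C$. The latter dominates by
\eqref{eq:nu}.
\end{proof}

\begin{prop}\label{prop:low2}
For $c$ as in Lemma \ref{lem:relay}, $\underline c_K\geq c-C/\ln K$ almost surely.
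\end{prop}

\begin{proof}
Note that $\epsilon<1/3$. Let $F_K$ be the translate of $F$ such that
$F_K/(1-F_K)=K^{-1+2\epsilon}\e^{\kappa_0\xi}$. Define
\[
f=\frac{F_K(2)}{\chi(2)}\chi\ \text{ on }(-\infty,2],\qquad
f=F_K\ \text{ on }[2,+\infty),\qquad W_i=\max(w_i,f).
\]
Outside $[1,3]$, $\W$ satisfies \eqref{eq:sub} by gluing. On $[1,3]$ we have
$W_1=w_1$. If $W_i=f$ there with $i\neq1$, the terms involving $f$ are
$O(K^{-1+2\epsilon})$, whereas $K^{-\beta}m_{1,i}W_1\geq K^{-1+3\epsilon}/C$.
So $\W$ is a subsolution. Let $\Pi$ be its product.

We use Subsection \ref{sub:lower} with
\[
V(\xi)=K^{-1+\epsilon}\min(\xi_+,1)\,\e^{\kappa_0\xi},\qquad
A=\frac{\ln K}{\kappa_0},\qquad T=(\ln K)^2 .
\]
Where $V\leq1$, we have
$-\ln(1-W_i)\geq C^{-1}\ln(1+K^\epsilon V)\geq C^{-1}V\ln K$. Hence
$\Pi(0)\leq K^{-1/C}$. Before $\tau$, all individuals have $\xi\leq A+1$. Lemma
\ref{lem:product}(ii), with $\Theta=K^{2\epsilon}/C$, gives
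\[
\E[\Pi(\tau)]\leq K^{-1/C}+CK^{-\epsilon}(\ln K)^4 .
\]
Since $V(A)>1$, on $\mathsf{Ret}$ no individual has $\xi\geq0$ at time $\tau$, and
so $\Pi(\tau)=1$. Thus $\Prob(\mathsf{Ret})=o(1/\ln K)$, and Lemma \ref{lem:lower}
applies.
\end{proof}

Theorem \ref{thm:rare} follows from Propositions \ref{prop:up2} and \ref{prop:low2}.

\section{Discussion}

\subsection{At which order does the competition matter?}

Replacing $\mathbf C$ by $\mathbf C/\alpha$ is the same as replacing $K$ by
$\alpha K$, and
\[
c_{\alpha K}-c_K\sim\frac{\pi^2\mu\lambda''(\mu)\ln\alpha}{(\ln K)^3}.
\]
By Theorem \ref{thm:fixed}, for a large fixed $\alpha$, the speeds associated with
$\mathbf C$ and $\mathbf C/\alpha$ differ by at least $(\ln K)^{-3}$ for large $K$.
The theorem therefore gives every term of the expansion that does not depend on
the competition. No information on the wake is needed, so the result also covers
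the bistable examples of \cite[Section 5.1]{G2}.

\subsection{Where does the factor $1-2\beta$ come from?}

The subsolution of Lemma \ref{lem:relay} encodes a relay, which can be described
heuristically in the frame of speed $c$. A saturated colony of type $2$ produces
$K^{1-\beta}$ mutants of type $1$. These run ahead while thinning out, until only
$K^\beta$ are left, just enough to produce one mutant of type $2$. They have then
gained a distance $(1-2\beta)\ln K/z_1^+$. The new mutant grows into a saturated
colony and loses a distance $\ln K/z_2^-$ meanwhile. The relay keeps up with the
frame when $z_1^+\leq(1-2\beta)z_2^-$.

\subsection{What is not covered?}

We bound $\underline c_K$ and $\overline c_K$ but do not prove that they coincide
for fixed $K$. Space is a lattice, and we do not treat stochastic partial
differential equations. The lower bounds use the fact that individuals die only
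through competition. With additional natural deaths, one would have to condition
on survival. Finally, Theorem \ref{thm:rare} assumes that every type can mutate
directly into every other one. On a sparser mutation graph a relay may need
several consecutive mutations, and we expect the limiting speed to depend on the
graph.

\begin{thebibliography}{99}

\bibitem{BG} J. B\'erard and J.-B. Gou\'er\'e. Brunet--Derrida behavior of
branching-selection particle systems on the line. \emph{Comm. Math. Phys.} 298, 2010.

\bibitem{BBS} J. Berestycki, N. Berestycki and J. Schweinsberg. The genealogy of
branching Brownian motion with absorption. \emph{Ann. Probab.} 41, 2013.

\bibitem{BD} \'E. Brunet and B. Derrida. Shift in the velocity of a front due to a
cutoff. \emph{Phys. Rev. E} 56, 1997.

\bibitem{BDMM} \'E. Brunet, B. Derrida, A. H. Mueller and S. Munier.
Phenomenological theory giving the full statistics of the position of fluctuating
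pulled fronts. \emph{Phys. Rev. E} 73, 2006.

\bibitem{Co} J. E. Cohen. Convexity of the dominant eigenvalue of an essentially
nonnegative matrix. \emph{Proc. Amer. Math. Soc.} 81, 1981.

\bibitem{EC1} E. C. Elliott and S. J. Cornell. Dispersal polymorphism and the speed
of biological invasions. \emph{PLoS ONE} 7, 2012.

\bibitem{EC2} E. C. Elliott and S. J. Cornell. Are anomalous invasion speeds robust
to demographic stochasticity? \emph{PLoS ONE} 8, 2013.

\bibitem{G1} L. Girardin. Non-cooperative Fisher--KPP systems: traveling waves and
long-time behavior. \emph{Nonlinearity} 31, 2018. arXiv:1612.05774.

\bibitem{G2} L. Girardin. Non-cooperative Fisher--KPP systems: asymptotic behavior
of traveling waves. \emph{Math. Models Methods Appl. Sci.} 28, 2018. arXiv:1707.08770.

\bibitem{GRG} Q. Griette, G. Raoul and S. Gandon. Virulence evolution at the front
line of spreading epidemics. \emph{Evolution} 69, 2015.

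\bibitem{HNRR} F. Hamel, J. Nolen, J.-M. Roquejoffre and L. Ryzhik. A short proof
of the logarithmic Bramson correction in Fisher--KPP equations.
\emph{Netw. Heterog. Media} 8, 2013.

\bibitem{KC} V. A. Keenan and S. J. Cornell. Anomalous invasion dynamics due to
dispersal polymorphism and dispersal--reproduction trade-offs.
\emph{Proc. R. Soc. B} 288, 2021.

\bibitem{Ma} P. Maillard. Speed and fluctuations of $N$-particle branching Brownian
motion with spatial selection. \emph{Probab. Theory Related Fields} 166, 2016.

\bibitem{MP} P. Maillard and S. Penington. Branching random walk with non-local
competition. \emph{J. Lond. Math. Soc.} 109, 2024.

\bibitem{McK} H. P. McKean. Application of Brownian motion to the equation of
Kolmogorov--Petrovskii--Piskunov. \emph{Comm. Pure Appl. Math.} 28, 1975.

\bibitem{MBC} A. Morris, L. B\"orger and E. Crooks. Individual variability in
dispersal and invasion speed. \emph{Mathematics} 7, 2019.

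\bibitem{MMQ} C. Mueller, L. Mytnik and J. Quastel. Effect of noise on front
propagation in reaction-diffusion equations of KPP type. \emph{Invent. Math.} 184, 2011.

\end{thebibliography}

\end{document}
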